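# The constant problem for sine, Airy and Bessel determinants on any number of intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large gap asymptotics of the sine, Airy and Bessel point processes on any finite number of intervals, including the multiplicative constant. For the sine kernel this completes the 1997 expansion of Deift, Its and Zhou and proves a formula proposed by Fahs and Krasovsky. The constant was previously known for at most two intervals. We need no Diophantine or ergodicity assumption. The proof combines Riemann–Hilbert steepest descent with a deformation that shrinks the gaps while keeping the argument of the theta function fixed.

## 1. Introduction

Consider the kernels

$$K_{\sin}(x,y)=\frac{\sin(x-y)}{\pi(x-y)},\qquad K_{\rm Ai}(x,y)=\frac{\operatorname{Ai}(-x)\operatorname{Ai}'(-y)-\operatorname{Ai}'(-x)\operatorname{Ai}(-y)}{y-x},$$

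$$K_{\rm Be}(x,y)=\frac{J_\alpha(\sqrt x)\sqrt y\,J_\alpha'(\sqrt y)-\sqrt x\,J_\alpha'(\sqrt x)J_\alpha(\sqrt y)}{2(x-y)},\qquad \alpha>-1.$$

They act on $\Sigma=\mathbb R$, $\mathbb R$ and $(0,\infty)$ respectively. The Airy kernel is reflected so that its bulk lies to the right. The determinant $P(J)=\det(1-K)_{L^2(J)}$ is the probability that the point process has no point in $J$.

For one large interval the following formulas are known. Here $c_0=\frac1{12}\log2+3\zeta'(-1)$ is the Widom–Dyson constant and $G$ is Barnes' function.

$$\log P_{\sin}((-L,L))=-\tfrac12L^2-\tfrac14\log L+c_0+o(1),\tag{1.1}$$

$$\log P_{\rm Ai}((-\infty,b))=-\tfrac1{12}b^3-\tfrac18\log b+\tfrac1{24}\log2+\zeta'(-1)+o(1),\tag{1.2}$$

$$\log P_{\rm Be}((0,b))=-\tfrac b4+\alpha\sqrt b-\tfrac{\alpha^2}4\log b+\log\frac{G(1+\alpha)}{(2\pi)^{\alpha/2}}+o(1).\tag{1.3}$$

They were proved in [K, E1], [DIK, BBD] and [E2, DKV] respectively.

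### Previous results for several intervals

- **Sine kernel.** Widom [W] found the leading term. Deift, Its and Zhou [DIZ] found the theta-function oscillations. Their logarithmic coefficient is an unevaluated time average, their sharp error term needs a Diophantine condition, and their constant is undetermined. Fahs and Krasovsky [FK] found the constant for two intervals and proposed the general formula in a footnote.
- **Airy kernel.** Blackstone, Charlier and Lenells treated the two genus-one configurations without the constant [BCL1, BCL2], and conjectured the expansion for several bulk intervals. Krasovsky and Maroudas [KM] found the constant for a half-line together with one interval.
- **Bessel kernel.** Blackstone, Charlier and Lenells [BCL3] treated any number of intervals, the first adjacent to $0$. They evaluate the logarithmic coefficient under an ergodicity assumption and obtain a vanishing error under a Diophantine assumption. The constant is undetermined.

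### What is new

We obtain the expansion, with its constant and an error $O(1/s)$ in the natural large parameter $s$, for all three kernels and any number of intervals. There is no arithmetic assumption.

### Method and credit

We use the Deift–Zhou analysis in the form developed by Vanlessen for Laguerre-type weights [V, §§3–4]: Bessel parametrices at hard edges, an Airy parametrix at a soft edge, and a first correction computed by residues. Fixing the constant by separating the gaps is an idea of [FK].

The new step is to separate the gaps along a path on which all periods of the phase are constant. On such a path the residue theorem integrates the differential identity, and no averaging of oscillations is needed. Period-preserving deformations by comb maps are classical in spectral theory [MO], and fixed filling fractions are used for multi-cut matrix models in [BG]. Constants for multi-cut Hankel determinants with soft edges were found in [CFWW].

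## 2. The result

Let $\mathcal I=\bigcup_{j=1}^k(a_j,b_j)$ with $a_1<b_1<\dots<a_k<b_k$. There are five cases.

| Case | Kernel | $J$ | $\varphi_\infty(z)$ | $d$ | $\rho(z)$ |
|---|---|---|---|---|---|
| (S) | sine | $\mathcal I$ | $z$ | $1$ | $1$ |
| (A) | Airy | $\mathcal I$ | $\frac23z^{3/2}$ | $\frac32$ | $\sqrt{z-b_0}$ |
| (A′) | Airy | $(-\infty,b_0)\cup\mathcal I$ | $\frac23z^{3/2}$ | $\frac32$ | $\frac{z-x_0}{\sqrt{z-b_0}}$ |
| (B) | Bessel | $\mathcal I$ | $\sqrt z-\frac{\pi\alpha}2$ | $\frac12$ | $\frac1{2\sqrt z}$ |
| (B′) | Bessel | $(0,b_0)\cup\mathcal I$ | $\sqrt z-\frac{\pi\alpha}2$ | $\frac12$ | $\frac{z-x_0}{2z\sqrt{z-b_0}}$ |

We assume $a_1>0$ in (A) and (B), and $0<b_0<a_1$ in (A′) and (B′). In (B) put $b_0=0$. In (A) the soft edge $b_0<a_1$ is an unknown.

**The phase.** Define $\varphi$ in the upper half-plane $\mathbb H$, with principal square roots, by

$$\varphi'(z)=\rho(z)\prod_{j=1}^k\frac{z-x_j}{\sqrt{z-a_j}\sqrt{z-b_j}},\qquad \varphi(z)-\varphi_\infty(z)\to0\quad(z\to\infty).\tag{2.1}$$

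Here $x_j\in(a_j,b_j)$, $x_0<b_0$, and we require

$$\int_{a_j}^{b_j}\varphi'(x)\,dx=0\quad(1\le j\le k),\qquad \operatorname{Res}_0\varphi'=\tfrac{i\alpha}2\ \text{ in (B′)}.\tag{2.2}$$

Values on $\mathbb R$ are taken from above. Lemma 3 shows that these conditions determine $\varphi$.

The *bands* are the components of $(b_0,\infty)\setminus\overline{\mathcal I}$, or of $\mathbb R\setminus\overline{\mathcal I}$ in (S). The phase is real on the bands. On $(a_j,b_j)$ its real part is a constant $u_j$.

Let $F$ be the coefficient of $1/z$ in the expansion of $\varphi_\infty'(\varphi-\varphi_\infty)$ at infinity. In (B′), add $\alpha\ell/2$ to it, where

$$\ell=\lim_{z\to0}\left(\operatorname{Im}\varphi(z)-\tfrac\alpha2\log|z|\right).$$

**Endpoints.** Let $\mathcal E$ consist of all $a_j$ and $b_j$, including $b_0$ except in (S). Put $\chi_{a_j}=-1$ and $\chi_{b_j}=1$. Define $c_e>0$ by

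$$|\varphi(z)-\varphi(e)|\sim c_e|z-e|^{\nu_e}\qquad(z\to e).$$

We set $(\nu_e,\kappa_e)=(\frac12,-\frac18)$, with two exceptions at $e=b_0$. There the pair is $(\frac32,-\frac1{24})$ in (A) and $(\frac12,\frac{4\alpha^2-1}8)$ in (B).

**The theta function.** In (S), call $(a_1,b_1)$ the reference gap and put $v_j=(u_j-u_1)/\pi$ for $2\le j\le k$. Otherwise the reference gap is $(-\infty,b_0)$, and $v_j=u_j/\pi$ for $1\le j\le k$.

For the same indices, let $\omega_j(z)\,dz$ be the holomorphic differentials on $y^2=\prod_{e\in\mathcal E}(z-e)$ normalised by $2\int_{a_i}^{b_i}\omega_j=\delta_{ij}$. With $z_*$ in the reference gap and paths in $\mathbb H$, set

$$\tau_{ij}=2i\operatorname{Im}\int_{a_i}^{z_*}\omega_j,\qquad \theta(v)=\sum_{n}\exp(\pi i\,n\cdot\tau n+2\pi i\,n\cdot v).$$

The sum is over integer vectors. In genus zero, $\theta=1$.

Finally, define

$$\mathcal F(J)=F+\log\frac{\theta(v)}{\theta(0)}+\frac18\sum_{e<e'}\chi_e\chi_{e'}\log(e'-e)+\sum_e\kappa_e\log c_e+k\left(\tfrac13\log2+3\zeta'(-1)\right)+C_{\rm edge},$$

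where

$$C_{\rm edge}=\begin{cases}0&\text{in (S), (B)},\\ \frac1{24}\log\frac23&\text{in (A)},\\ \frac1{24}\log2+\zeta'(-1)&\text{in (A′)},\\ \log G(1+\alpha)-\frac\alpha2\log2\pi+\frac{\alpha^2}2\log2&\text{in (B′)}.\end{cases}$$

**Theorem 1.** *Fix $J$ in any of the five cases, and put $s=r^d$. Then*

$$\log P(rJ)=\mathcal F(rJ)+O(1/s)\qquad(r\to\infty).$$

By scaling, the coefficient of $\log r$ is $-kd/4$ in (S), (A) and (B). It is $-(3k+1)/8$ in (A′) and $-(k+2\alpha^2)/8$ in (B′).

In (S), put $q(z)=\prod_j(z-x_j)$. Then $c_e=2|q(e)|\prod_{e'\ne e}|e-e'|^{-1/2}$, and substitution gives the formula proposed in [FK].

**Corollary 2.** *For the sine kernel and every $k\ge1$, with $F,v,\theta,q$ those of $J$,*

$$\begin{aligned}\log P(sJ)={}&s^2F-\frac k4\log s+\log\frac{\theta(sv)}{\theta(0)}+\frac14\sum_{i<j}\log\big[(a_j-a_i)(b_j-b_i)\big]\\&-\frac18\sum_j\log|q(a_j)q(b_j)|+kc_0+O(1/s).\end{aligned}$$

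**The case $k=0$.** In (S), (A) and (B) we have $\log P=\mathcal F=0$. In (A′),

$$\varphi=\tfrac23(z-b_0)^{3/2}+b_0(z-b_0)^{1/2},\qquad F=-\tfrac1{12}b_0^3,\qquad c_{b_0}=b_0.$$

In (B′), $\varphi=\sqrt{z-b_0}-\alpha\arctan\sqrt{(z-b_0)/b_0}$, which gives

$$F=-\tfrac14b_0+\alpha\sqrt{b_0}-\tfrac{\alpha^2}2\log(2\sqrt{b_0}),\qquad c_{b_0}=1-\alpha/\sqrt{b_0}.$$

Thus (1.2) and (1.3) say exactly that $\log P-\mathcal F\to0$ when $k=0$.

## 3. The phase and its deformation

Write $a_j=m_j-\lambda_j$, $b_j=m_j+\lambda_j$ and $x_j=m_j+\lambda_j\xi_j$. The phase of $rJ$ at the point $rz$ equals $s\varphi(z)$, where $\varphi$ is the phase of $J$ with $\alpha$ replaced by $\eta=\alpha/s$. Put $\eta=0$ for the sine and Airy kernels.

**Lemma 3.** *The phase exists and is unique, provided that $\eta$ is small in (B′).*

*Proof.* Except in (A), the conditions form a square linear system for the coefficients of the monic numerator $q=\prod(z-x_j)$. A solution of the homogeneous system is a polynomial of degree less than $k$, multiplied by $z$ in (B′). By (2.2) it has a zero in each bounded gap, so it vanishes. Hence $q$ exists, is unique, and has a zero in each bounded gap.

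In (S), collapsing a large circle onto the gaps shows that $\varphi'$ has no residue at infinity. In (B′) we have $x_0=O(\eta)$, so $x_0<b_0$. In (A′) the condition at infinity is

$$x_0=\tfrac12b_0+\sum_j(m_j-x_j).\tag{3.1}$$

It remains to show $x_0<b_0$ in (A′), and to treat (A).

Extend $U=\operatorname{Im}\varphi$ and $U_\infty=\operatorname{Im}\varphi_\infty$ evenly across $\mathbb R$. Then $U$ is harmonic off the closed bands, and $U_\infty$ is subharmonic. For $b_0>0$, the difference $U-U_\infty$ vanishes on the bands and at infinity. The minimum principle gives $U\ge U_\infty>0$ in $\mathbb H$ near $b_0$. The local form of (2.1) then forces $x_0<b_0$.

The linear system of (A′) is solvable for every $b_0<a_1$, and (3.1) gives $x_0>b_0$ as $b_0\to-\infty$. So $q(b_0)=0$ for some $b_0$, and this yields the phase in (A).

For uniqueness in (A), let $U,\tilde U$ come from soft edges $b_0\le\tilde b_0$. Both are subharmonic, and $\tilde U\le0$ on $(-\infty,\tilde b_0]$. The maximum principle off the bands of $U$ gives $U\ge\tilde U$. Off the bands of $\tilde U$ it gives $U\le\tilde U$. ∎

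From now on $z$ is the scaled variable, and $\varphi,F,u_j,v,c_e$ refer to the phase with parameter $\eta$. Then

$$\mathcal F(rJ)=s^2F+\log\frac{\theta(sv)}{\theta(0)}+\frac18\sum_{e<e'}\chi_e\chi_{e'}\log(e'-e)+\sum_e\kappa_e\log c_e+C(s),\tag{3.2}$$

where $C(s)$ does not depend on the endpoints. During deformations we drop the positivity assumptions in the Airy cases and ask only that a phase exist.

Write $\varphi(x_j)=u_j+ih_j$, so that $h_j>0$. Put $h_0=\operatorname{Im}\varphi(x_0)$ in (A′) and $h_0=\sqrt{b_0}$ in (B′). In the other cases there is no $h_0$. We call

$$p=(u,h,h_0)=(u_1,\dots,u_k,h_1,\dots,h_k,h_0)$$

the *coordinates* of the configuration. The unscaled configuration has coordinates $sp$. Let $p_*$ be the coordinates of the given $J$ at $\eta=0$.

**Lemma 4.** *Near $J$, and for small $\eta$, $p$ is a smooth coordinate system on configurations. For $(p,\eta)$ near $(p_*,0)$ and $0<\varepsilon\le1$ there are configurations $J(p,\eta,\varepsilon)$ with coordinates $(u,\varepsilon h,h_0)$, such that $J(p_*,0,1)=J$.*

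*Their parameters $m_j,\lambda_j,\xi_j,b_0,x_0$ are smooth up to $\varepsilon=0$. At $\varepsilon=0$ the phase is a phase $\varphi^0$ with $k=0$, the $m_j$ are distinct interior points of its band, and*

$$\lambda_j=\xi_j=0,\qquad \partial_\varepsilon\lambda_j=h_j/(\varphi^0)'(m_j).\tag{3.3}$$

*Proof.* First take $(p,\eta)=(p_*,0)$. The bounded harmonic function $\arg\varphi'$ has boundary values in $\{0,\pm\pi/2\}$. So $\operatorname{Re}\varphi'>0$, and $\varphi$ is univalent in $\mathbb H$.

Following the boundary shows that $\varphi(\mathbb H)$ is a base domain with the slits $[u_j,u_j+ih_j]$ removed. The base domain is:

- $\mathbb H$ in (S);
- the first quadrant in (B) and (B′);
- the sector $0<\arg\varphi<3\pi/2$ in (A);
- the same sector minus $[0,ih_0]$ in (A′).

Replace $h_j$ by $\varepsilon h_j$ for $j\ge1$, and take a Riemann map from $\mathbb H$ onto the new domain that fixes infinity. Normalise it by $\varphi-\varphi_\infty\to0$, and also by $\varphi(b_0)=0$ in the Bessel cases. By the Schwarz–Christoffel formula it satisfies (2.1) and (2.2). By Carathéodory's theorem its prevertices are continuous in $\varepsilon\in[0,1]$. As $\varepsilon\to0$, the points $a_j,x_j,b_j$ merge at the preimage of $u_j$.

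Now regard the parameters as unknowns. The conditions (2.2), the condition (3.1) in the Airy cases (with $x_0=b_0$ in (A)), and the prescribed coordinates form a square real-analytic system. Off its solution set, $\varphi$ means the primitive with the same constant term at infinity as $\varphi_\infty$. We show that the linearisation is injective along our path. Let a dot denote a variation in its kernel.

*Suppose $\varepsilon>0$.* In (B′) we have $\dot b_0=\dot x_0=0$, so this case is a translate of (B). Both $\dot\varphi$ and $\varphi'$ are real on the bands and imaginary on the rest of $\mathbb R$. Hence $\dot\varphi/\varphi'$ extends across $\mathbb R$ by reflection. It is bounded near $\mathcal E$. It has no pole at $x_j$, because $\dot\varphi(x_j)$ is the variation of a prescribed critical value. So it is entire.

In (S), (A) and (A′) this entire function tends to zero at infinity. In (B) it is bounded and vanishes at $b_0$. Thus $\dot\varphi=0$, and the variation is zero.

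*Suppose $\varepsilon=0$.* Let $\rho_j$ be $\varphi'$ with its $j$th factor removed. Near $\varepsilon=0$ we write the three equations for the $j$th gap as

$$\int_{-1}^1\frac{(x-\xi_j)\rho_j(m_j+\lambda_jx)}{\sqrt{1-x^2}}\,dx=0,\qquad \lambda_j\int_{-1}^{\xi_j}\frac{(\xi_j-x)\rho_j(m_j+\lambda_jx)}{\sqrt{1-x^2}}\,dx=\varepsilon h_j,$$

$$\frac1\pi\operatorname{Im}\int_{\Gamma_j}\frac{\varphi(z)\,dz}{\sqrt{z-a_j}\sqrt{z-b_j}}=u_j.$$

Here $\Gamma_j$ is a fixed counterclockwise upper semicircle around the gap. These equations are analytic through $\lambda_j=0$, and the first shows that $\xi_j\to0$.

At $\varepsilon=0$ the second equation gives $\dot\lambda_j=0$, and then the first gives $\dot\xi_j=0$. The equations for $b_0$ and $x_0$ reduce to those for $k=0$, so their variations vanish. The third equation now gives $(\varphi^0)'(m_j)\dot m_j=0$.

The implicit function theorem and compactness of $[0,1]$ give the required family. The second equation gives (3.3). ∎

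In (A′) the limiting configuration has $x_0=b_0/2<b_0$, so $b_0>0$ there. All estimates below are uniform for $p$ in a small closed ball around $p_*$.

## 4. Steepest descent, uniformly as the gaps shrink

Let $\sigma_3=\operatorname{diag}(1,-1)$, let $\sigma_+$ and $\sigma_-$ be the upper and lower off-diagonal matrix units, and put $\sigma=\sigma_+-\sigma_-$. Throughout this section

$$J=J(p,\alpha/s,\varepsilon),\qquad t=s\varepsilon\ge t_0,$$

where $t_0$ is a large constant.

### 4.1 The model functions

For the sine kernel put $\psi^-=(\mathrm e^{-iz},0)^T$ and $\psi^+=(0,\mathrm e^{iz})^T$. Otherwise put $\psi^\pm=2^{-1/2}(y^\pm,-iDy^\pm)^T$, where

$$y^\pm=\sqrt\pi\,\big(\operatorname{Ai}(-z)\mp i\operatorname{Bi}(-z)\big),\quad D=\partial_z\qquad\text{(Airy)},$$

$$y^\pm=\sqrt{\pi/2}\,H^{(1,2)}_\alpha(\sqrt z),\quad D=2z\partial_z\qquad\text{(Bessel)}.$$

With $f=\psi^++\psi^-$, each kernel equals $\det(f(y),f(x))/(2\pi i(x-y))$.

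Let $\Phi=(f,\psi^+)$ above $\mathbb R$ and $\Phi=(f,-\psi^-)$ below it. Then $\det\Phi=1$ and $\Phi_+=\Phi_-(I+\sigma_+)$ on $\Sigma$. In the Bessel case there is also the jump $\mathrm e^{\pi i\alpha\sigma_3}$ on $(-\infty,0)$.

Take a lens around $(0,\infty)$ whose lips lie in $\pi/6\le|\arg z|\le\pi/3$ near infinity. For the sine kernel take its mirror image as well. Let $L=I\mp\sigma_-$ in the upper and lower parts of a lens, and $L=I$ outside. Put $g_\infty=-i\varphi_\infty$ in $\mathbb H$ and $g_\infty(\bar z)=\overline{g_\infty(z)}$.

The classical Airy and Hankel expansions give

$$\Phi L=N_\infty\left(I+N_\infty^{-1}\Delta_\infty N_\infty+O(|z|^{-2d})\right)\mathrm e^{g_\infty\sigma_3}.\tag{4.1}$$

For the sine kernel, $\Delta_\infty=0$, and $N_\infty$ equals $I$ above $\mathbb R$ and $\sigma^{-1}$ below. For the other two kernels put $\hat g_\infty=g_\infty-g_\infty(0)$ in each half-plane. Then

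$$N_\infty=\frac{(-z)^{-\sigma_3/4}}{\sqrt2}\begin{pmatrix}1&-i\\-i&1\end{pmatrix},\qquad \Delta_\infty=\frac1{\hat g_\infty}\begin{pmatrix}0&\beta_1z^{-1/2}\\ \beta_2z^{1/2}&0\end{pmatrix}.$$

The formula for $\Delta_\infty$ is read in $\mathbb H$ and defines a rational function. The constants $(\beta_1,\beta_2)$ are $(-\frac5{72},\frac7{72})$ for Airy and $(\frac{4\alpha^2-1}8,\frac{4\alpha^2+3}8)$ for Bessel.

In $\mathbb H$ we have $M_\infty:=N_\infty\sigma_3N_\infty^{-1}=-z^{-1/2}\sigma_+-z^{1/2}\sigma_-$. Direct calculation gives

$$\hat g_\infty\operatorname{tr}(M_\infty\Delta_\infty')=\frac\kappa z,\qquad \hat g_\infty[\Delta_\infty,M_\infty]=\text{const},\qquad \operatorname{tr}(M_\infty N_\infty'N_\infty^{-1})=0.\tag{4.2}$$

Here $\kappa=\beta_1(d+\frac12)+\beta_2(d-\frac12)$. This equals $-\frac1{24}$ for Airy and $\frac{4\alpha^2-1}8$ for Bessel.

### 4.2 The differential identity

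We use the standard theory of integrable operators [IIKS, DIZ]. Since $P(rJ)>0$, there is a matrix $Y$ with determinant one, analytic off $\overline{rJ}$, such that $Y=I+O(1/z)$ at infinity and $Y_+=Y_-(I-\Phi\sigma_+\Phi^{-1})$ on $rJ$. The matrix $\Psi(z)=Y(rz)\Phi(rz)$ has the following properties.

1. It has the jumps of $\Phi$, except that it has no jump on $J$.
2. At each $a_j$ and $b_j$ that is an endpoint of $J$,
$$\Psi=H_e(z)\left(I-\frac{\chi_e}{2\pi i}\log\big(\chi_e(e-z)\big)\sigma_+\right)$$
with $H_e$ analytic. In (B′), $\Psi z^{-\alpha\sigma_3/2}$ is analytic at $0$; see [BCL3, §2].
3. If $\Psi_1$ is its first column, the kernel of $(1-K1_{rJ})^{-1}K$ in the scaled variable is
$$K^J(x,y)=\frac{\det(\Psi_1(y),\Psi_1(x))}{2\pi i(x-y)}.\tag{4.3}$$

Put $Q=\frac12\operatorname{tr}(\Psi'\Psi^{-1})^2$. It is meromorphic, because the jumps are constant. Property 2 gives

$$\operatorname{Res}_eQ=-\frac{\chi_e}{2\pi i}(H_e^{-1}H_e')_{21}(e)=-\chi_eK^J(e,e).$$

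The right side is $\partial_e\log P(rJ)$. So for any variation of the endpoints we obtain the Jimbo–Miwa–Môri–Sato formula

$$\big(\log P(rJ)\big)^{\textstyle\cdot}=\sum_{e\in\mathcal E}\dot e\,\operatorname{Res}_eQ.\tag{4.4}$$

The term $e=b_0$ vanishes in (A), where $Q$ is analytic at $b_0$, and in (B), where $\dot b_0=0$.

### 4.3 Opening the lenses

Around each band, open the lens bounded by the lines leaving its finite endpoints at angle $\pi/4$ to the band. Put $g=-is\varphi$ in $\mathbb H$, extend it by $g(\bar z)=\overline{g(z)}$, and set $S=\Psi L\mathrm e^{-g\sigma_3}$. The jumps of $S$ are:

- $\sigma$ on the bands;
- $\mathrm e^{2i\vartheta_j\sigma_3}$ on $(a_j,b_j)$, where $\vartheta_j=su_j$;
- $I+\mathrm e^{-2g}\sigma_-$ on the lips;
- $I+\mathrm e^{2g}\sigma_+$ on $(-\infty,b_0)$, in (A) only.

In the Bessel cases the jump on the negative axis cancels, since $\operatorname{Re}(s\varphi)=-\pi\alpha/2$ there. In (B′), $S$ is analytic at $0$.

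Fix a small $\delta>0$. Let $D_e$ be the disc about $e$ of radius $\delta_e$, where $\delta_{b_0}=\delta$ and $\delta_e=\delta\varepsilon$ otherwise. On the lips outside these discs,

$$\operatorname{Re}g\ge cs\min\left(|\operatorname{Im}z|,|\operatorname{Im}z|^{1/2}\right).\tag{4.5}$$

Indeed, a band has harmonic measure at least $1/2$ from every point of its upper lens, so $|\arg\varphi'|\le\pi/4$ there. In (B′) the extra factor $(z-x_0)/z$ adds only $O(1/s)$. By Lemma 4, $|\varphi'|\asymp(1+|z|)^{d-1}$ on the upper half of the vertical segment from the band to $z$. Integrating $\operatorname{Re}\varphi'$ along that segment proves (4.5).

In (A), (2.1) also gives $g\le-cs|z-b_0|^{3/2}$ on $(-\infty,b_0-\delta)$.

### 4.4 The outer parametrix

Let $N$ have the jumps of $S$ on the bands and on $\mathcal I$, and no others. Require $N=O(|z-e|^{-1/4})$ at $\mathcal E$ and $N=(I+O(1/z))N_\infty$ at infinity. Put

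$$M=N\sigma_3N^{-1},\qquad X=N'N^{-1}.$$

**Lemma 5.** *The matrix $N$ exists, is unique, and has determinant one. It is smooth in the endpoints and in $\vartheta\bmod\pi$. Outside the discs $D_e$ it is $O((1+|z|)^{1/4})$, uniformly in $\varepsilon$ and $\vartheta$. At fixed $\vartheta$,*

$$\operatorname{Res}_e\tfrac12\operatorname{tr}X^2=\partial_e\left[\log\frac{\theta(sv)}{\theta(0)}+\frac18\sum_{e'<e''}\chi_{e'}\chi_{e''}\log(e''-e')\right].\tag{4.6}$$

Formula (4.6) is a form of the tau function of Kitaev and Korotkin [KK].

*Proof.* In (S), multiply $N$ on the right by $\mathrm e^{\mp i\vartheta_1\sigma_3}$ in the two half-planes. This removes the jump on the reference gap and leaves $X$ unchanged. In every case, a real Möbius map sending $z_*$ to infinity now gives the standard multi-cut outer problem.

We use its known solution [DIZ, §3; DKMVZ, §4.2], in the form given by the hyperelliptic Szegő kernel [F, Ch. I–II]. The solution normalised at $z_*$ exists and is smooth for all real $sv$. Its diagonal entries are

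$$\frac12\left(\frac{\gamma(z)}{\gamma(z_*)}+\frac{\gamma(z_*)}{\gamma(z)}\right)\frac{\theta(0)\,\theta\big(\int_{z_*}^z\omega\pm sv\big)}{\theta(sv)\,\theta\big(\int_{z_*}^z\omega\big)},\qquad \gamma=\prod_e(z-e)^{\chi_e/4}.$$

After the initial change is undone, the product of this solution with $N_\infty^{-1}$ is single-valued near infinity and $O(|z|^{1/2})$. It is therefore analytic there, and a constant left factor gives our normalisation. Uniqueness follows from Liouville's theorem.

Since $\det N=1$,

$$\operatorname{tr}\big(N(z_*)^{-1}N(z)\big)=2+\tfrac12(z-z_*)^2\operatorname{tr}X(z_*)^2+\cdots.$$

Compare this with the sum of the two diagonal entries. As $z_*$ is arbitrary in the reference gap, we obtain the identity of rational functions

$$\tfrac12\operatorname{tr}X^2=\left(\frac{\gamma'}\gamma\right)^2+\sum_{i,j}\omega_i\omega_j\left(\frac{\partial_i\partial_j\theta(sv)}{\theta(sv)}-\frac{\partial_i\partial_j\theta(0)}{\theta(0)}\right).$$

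Rauch's variational formula states that $\partial_e\tau_{ij}=4\pi i\operatorname{Res}_{z=e}\omega_i(z)\omega_j(z)$. Termwise differentiation of $\theta$ at fixed argument gives $4\pi i\,\partial_e\theta=\sum_{i,j}\partial_e\tau_{ij}\,\partial_i\partial_j\theta$. Taking residues proves (4.6).

For $\varepsilon$ bounded below, the uniform bound follows by compactness. For small $\varepsilon$, let $N_0=N_\infty(z-b_0)$, or $N_0=N_\infty$ in (S). Let $n$ be the outer solution of (S) for the gap $(-1,1)$ with $\vartheta=0$. In a fixed disc about $m_j$, the matrix

$$N_0^+(z)\,\mathrm e^{-i\vartheta_j\sigma_3}\,n\!\left(\frac{z-m_j}{\lambda_j}\right)\mathrm e^{\pm i\vartheta_j\sigma_3},\qquad \pm\operatorname{Im}z>0,$$

has the jumps of $N$. Here $N_0^+$ is the continuation of $N_0$ from above. On the boundary of the disc this matrix equals $(I+O(\varepsilon))N_0$.

By small-norm theory, $N$ is $I+O(\varepsilon)$ times these matrices in the fixed discs, and $I+O(\varepsilon)$ times $N_0$ outside them. This proves the bound. ∎

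### 4.5 The local parametrices

At the soft edge in (A) use the Airy model. At the origin in (B) use the Bessel model of order $\alpha$. At every other $e\in\mathcal E$ use the Bessel model of order $0$. At $e=a_j$, conjugate all model matrices by $\sigma_3$. In this subsection, $\Phi$ and the symbols with subscript $\infty$ refer to the model at $e$.

Define $w=w_e(z)$ on the adjacent band by

$$\varphi_\infty(w)-\varphi_\infty(0)=s|\varphi(z)-\varphi(e)|.$$

By (2.1) and Lemma 4, $w$ extends conformally to $D_e$, and $w'/w'(e)=1+O(\delta)$. Put $\hat g_e=g-g(e)$ in each half-plane. Then $\hat g_e=\hat g_\infty(w)$, and $|\hat g_e|\asymp s\delta_e$ on $\partial D_e$. Set

$$E_e=N\,\mathrm e^{(g-g_\infty(w))\sigma_3}N_\infty(w)^{-1},\qquad S_e=E_e\,\Phi(w)\,L\,\mathrm e^{-g\sigma_3}.$$

The function $g-g_\infty(w)$ equals $\mp i\vartheta_j$ at the endpoints of the $j$th gap, and $0$ at $b_0$. So $E_e$ has no jumps and is $O(|z-e|^{-1/2})$. It is therefore analytic in $D_e$.

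The matrix $SS_e^{-1}$ is also analytic in $D_e$. It has no jumps, and its singularity is at most a power of a logarithm, except at the origin in (B). At that point removability follows exactly as in [V, §3.8].

By (4.1) and Lemma 5, on $\partial D_e$ we have

$$S_eN^{-1}=I+\Delta_e+O\big((s\delta_e)^{-2}\big),\qquad \Delta_e=E_e\Delta_\infty(w)E_e^{-1}=O\big((s\delta_e)^{-1}\big).\tag{4.7}$$

Moreover $M=E_eM_\infty(w)E_e^{-1}$, so

$$\operatorname{tr}(M\Delta_e')=w'\operatorname{tr}(M_\infty\Delta_\infty')+\operatorname{tr}\big(E_e^{-1}E_e'[\Delta_\infty,M_\infty]\big).$$

The last identity in (4.2) gives $\operatorname{tr}(MX)=\operatorname{tr}(M_\infty E_e^{-1}E_e')$. Hence, by (4.2), as $z\to e$,

$$\hat g_e\operatorname{tr}(M\Delta_e')=\frac{\kappa_e}{z-e}+O(1),\qquad \operatorname{tr}(MX)=O(|z-e|^{-1/2}).\tag{4.8}$$

### 4.6 The small-norm problem

Let $R=SS_e^{-1}$ in $D_e$ and $R=SN^{-1}$ elsewhere. By (4.1) and $\varphi-\varphi_\infty=O(z^{-1/2})$, $R$ is bounded at infinity. Its jumps decay faster than any power there, so it has a limit, of determinant one. We normalise $R(\infty)=I$ by multiplying $\Psi$ on the left by a constant. This changes neither $Q$ nor (4.3).

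Orient the circles clockwise, and let $V$ be the jump of $R$. Let $\Delta$ equal $\Delta_e$ on $\partial D_e$ and zero elsewhere. The estimates of §4.3 and (4.7) give

$$\|V-I\|_\infty=O(1/t),\qquad \|V-I\|_2^2+\|V-I-\Delta\|_1=O(\varepsilon/t^2).$$

The contour consists of a bounded number of circles, segments and rays. It is thus uniformly Ahlfors regular, and its Cauchy operator $\mathcal C$ is uniformly bounded on $L^2$. For $t\ge t_0$ it follows that

$$R=I+\mathcal C[R_-(V-I)],\qquad \|R_--I\|_2=O(\|V-I\|_2).$$

Outside the discs, $\mathcal C[\Delta]$ is the sum $R_1$ of the principal parts of the $\Delta_e$. By Cauchy–Schwarz, near the circle $|z-e|=2\delta_e$,

$$R=I+R_1+O\!\left(\frac\varepsilon{t^2\delta_e}\right),\qquad R_1=O\!\left(\frac\varepsilon{t\delta_e}\right).$$

These estimates hold up to the lips and the ray in (A). Indeed, those contours can be moved locally by a small multiple of $\delta_e$ without changing the bounds on their analytic jumps. Cauchy's estimate then allows differentiation at the cost of a factor $1/\delta_e$.

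Outside the discs, $\Psi'\Psi^{-1}$ is conjugate to $g'M+X+R^{-1}R'$. On $|z-e|=2\delta_e$ we have $g'=O(s)$, $M=O(1)$ and $X=O(1/\delta_e)$. Squaring, taking the trace and integrating over this circle gives

$$\operatorname{Res}_eQ=\operatorname{Res}_e\Big[g'^2+g'\operatorname{tr}(MX)+\tfrac12\operatorname{tr}X^2+g'\operatorname{tr}(MR_1')\Big]+O\!\left(\frac1{s\varepsilon^2}\right).\tag{4.9}$$

## 5. Integration at fixed periods

Put $\Lambda=\log P(rJ)-\mathcal F(rJ)$.

**Proposition 6.** *Consider a variation in which $s$ and $u_1,\dots,u_k$ are fixed and all $\dot e=O(1)$. Then*

$$\dot\Lambda=O\!\left(\frac1{s\varepsilon^2}\right).$$

*Proof.* Because the $u_j$ are fixed, $\dot g$ has no jump off the bands, and it changes sign across the bands. The same holds for $g'$, $\operatorname{tr}(MX)$ and $\operatorname{tr}(MR_1')$. The product of $\dot g$ with any of these three functions is therefore rational.

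The values $g(e)$ are also fixed. Differentiating the local expansion of $\hat g_e$ gives

$$\dot g+\dot e\,g'=\left(\frac{\dot c_e}{c_e}+O(z-e)\right)\hat g_e.\tag{5.1}$$

At infinity $\dot g=O(z^{-1/2})$, and both traces are $O(z^{-3/2})$. In (B′), $\dot g$ and $N$ are analytic at $0$. The residue theorem gives

$$\sum_e\operatorname{Res}_e\dot g\operatorname{tr}(MX)=\sum_e\operatorname{Res}_e\dot g\operatorname{tr}(MR_1')=0.\tag{5.2}$$

Insert (4.9) into (4.4), and consider the four terms in turn.

*First term.* By (5.1), $(\dot g+\dot eg')g'$ is bounded at $e$. Hence

$$\sum_e\dot e\operatorname{Res}_eg'^2=s^2\sum_e\operatorname{Res}_e\varphi'\dot\varphi=s^2\dot F.\tag{5.3}$$

For the last equality, note that $\varphi'\dot\varphi=\varphi_\infty'\dot\varphi+O(z^{-2})$ at infinity. In (B′) there is one further pole, at $0$, with residue $-\eta\dot\ell/2$. It accounts for the extra term in the definition of $F$.

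*Second term.* By (5.2) it equals $\sum_e\operatorname{Res}_e(\dot g+\dot eg')\operatorname{tr}(MX)$. Each of these functions is bounded at $e$, by (4.8) and (5.1). So this term is zero.

*Third term.* By (4.6) it is the variation of the second and third terms of (3.2).

*Fourth term.* By (5.2) it equals $\sum_e\operatorname{Res}_e(\dot g+\dot eg')\operatorname{tr}(MR_1')$. Near $e$, the matrix $R_1-\Delta_e$ is analytic and $\hat g_eM$ is bounded. So we may replace $R_1$ by $\Delta_e$ in the residue at $e$. By (4.8) and (5.1), the result is $\sum_e\kappa_e\dot c_e/c_e$.

The four terms add up to the variation of (3.2). ∎

Apply the proposition to the variation in $\varepsilon$ from Lemma 4, and integrate. For every fixed $T\ge t_0$,

$$\big|\Lambda|_{\varepsilon=1}-\Lambda|_{\varepsilon=T/s}\big|\le C/T,\tag{5.4}$$

with $C$ independent of $s$ and $T$.

## 6. The constant

**Proposition 7.** *As $s\to\infty$, $\Lambda|_{\varepsilon=1}\to0$, uniformly for $p$ near $p_*$.*

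*Proof.* Fix $T$ and take $\varepsilon=T/s$. Let $J^0=J\setminus\mathcal I$, regarded as a configuration with $k=0$, and let $\varphi^0$ be its phase. We compare $J$ with $J^0$, first for $P$ and then for $\mathcal F$.

*The determinant.* Factorising the Fredholm determinant gives

$$P(rJ)=P(rJ^0)\det(1-K^{J^0})_{L^2(\mathcal I)}.$$

Apply Section 4 to $J^0$, with $k=0$ and $t=s$. Near the points $m_j$,

$$\Psi_1=RN_+\,\big(\mathrm e^{-is\varphi^0},\mathrm e^{is\varphi^0}\big)^T.$$

The matrix $RN_+$ has determinant one, and it is bounded together with its derivative. So by (4.3), for $x,y$ in the same interval of $\mathcal I$,

$$K^{J^0}(x,y)=\frac{\sin\big(s(\varphi^0(x)-\varphi^0(y))\big)}{\pi(x-y)}+O(1).$$

For $x,y$ in different intervals the kernel is $O(1)$.

Rescale the $j$th interval about $m_j$ by the factor $s(\varphi^0)'(m_j)$. By (3.3) it converges to $(-Th_j,Th_j)$. The rescaled kernel converges uniformly to a direct sum of sine kernels. Hadamard's inequality justifies passing to the limit in the Fredholm series, so

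$$P(rJ)/P(rJ^0)\longrightarrow\prod_jP_{\sin}((-Th_j,Th_j)).\tag{6.1}$$

*The leading term of $\mathcal F$.* By (2.1) and (3.3),

$$c_{a_j}^2,\ c_{b_j}^2=2\lambda_j\big((\varphi^0)'(m_j)\big)^2+O(\varepsilon^2).\tag{6.2}$$

Formula (5.3) reads $\dot F=-\frac14\sum\chi_ec_e^2\dot e$, where the sum is over the endpoints with $\nu_e=\frac12$. So the $j$th gap contributes $-\varepsilon h_j^2+O(\varepsilon^2)$ to $\partial_\varepsilon F$.

The endpoint $b_0$ contributes only in (A′). There $x_j-m_j=O(\varepsilon^2)$, so (2.1) and (3.1) show that $c_{b_0}$ differs by $O(\varepsilon^2)$ from its value for $J^0$. Thus in every case

$$\partial_\varepsilon\big(F(J)-F(J^0)\big)=-\varepsilon\sum_jh_j^2+O(\varepsilon^2).$$

The difference $F(J)-F(J^0)$ vanishes at $\varepsilon=0$. Integrating, we find

$$s^2\big(F(J)-F(J^0)\big)\to-\tfrac12\sum_j(Th_j)^2.$$

*The theta term.* Let $W_j$ be the bounded harmonic function in $\mathbb H$ that equals $1$ on the $j$th gap, vanishes on the other gaps (including the reference gap), and has zero normal derivative on the bands. Then

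$$-2\operatorname{Im}\int_{z_*}^z\omega_j=\sum_i(\operatorname{Im}\tau_{ij})W_i.$$

By the Cauchy–Riemann equations, the outward flux of this function through the $i$th gap is $\delta_{ij}$. Green's formula gives

$$\big((\operatorname{Im}\tau)^{-1}\big)_{ij}=\int_{\mathbb H}\nabla W_i\cdot\nabla W_j.$$

Dirichlet's principle with a logarithmic cutoff bounds this matrix by $O(1/\log(1/\varepsilon))$. Hence $\theta\to1$, uniformly for real arguments.

*The logarithmic terms.* The terms pairing $a_j$ and $b_j$ with any third endpoint cancel in the limit, since $\chi_{a_j}=-\chi_{b_j}$. The terms $\kappa_{b_0}\log c_{b_0}$ for $J$ and $J^0$ also cancel in the limit. In unscaled variables, the $j$th gap leaves

$$-\tfrac18\log\big(s^2(b_j-a_j)c_{a_j}c_{b_j}\big)\longrightarrow-\tfrac14\log(2Th_j),$$

by (6.2).

Since $\frac13\log2+3\zeta'(-1)-\frac14\log2=c_0$, these three limits give

$$\mathcal F(rJ)-\mathcal F(rJ^0)\longrightarrow\sum_j\left(-\tfrac12(Th_j)^2-\tfrac14\log(Th_j)+c_0\right).\tag{6.3}$$

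We checked in Section 2 that $\log P(rJ^0)-\mathcal F(rJ^0)\to0$. Let $\mathcal R(L)$ be the $o(1)$ term in (1.1). Then (6.1) and (6.3) give

$$\Lambda|_{\varepsilon=T/s}\longrightarrow\sum_j\mathcal R(Th_j),$$

uniformly in $p$. Combine this with (5.4) and let $T\to\infty$. ∎

## 7. The error term

It remains to improve $o(1)$ to $O(1/s)$. Take $\varepsilon=1$, and regard $\Lambda$ as a function of the unscaled coordinates $\hat p=sp$, in a narrow truncated cone around the ray through $p_*$. This is well defined, by scaling and the local uniqueness in Lemma 4.

Proposition 7 says that $\Lambda\to0$ at infinity in the cone. Proposition 6 gives

$$\partial\Lambda/\partial\hat h_j=O(s^{-2})\tag{7.1}$$

for every $h$-coordinate, including $\hat h_0$.

Now vary $\hat u_j$. By Lemma 5 and (4.7), $N$ and $sR_1$ are smooth functions of $p$, $\eta$ and $\vartheta=\hat u\bmod\pi$. Thus (4.4), (4.9) and (3.2) give

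$$\frac{\partial\Lambda}{\partial\hat u_j}=\sum_{n=-1}^1s^nA_n(p,\eta,\vartheta)+O(s^{-2}),$$

with smooth functions $A_n$, which we may take to be real.

Let $\mathbf e_j$ be the unit vector in the direction $\hat u_j$. Integrate over an interval of length $\pi$ in this direction, and Taylor expand in $1/s$, using $\eta=\alpha/s$. We obtain smooth real functions $B_n$ such that

$$\Lambda(\hat p+\pi\mathbf e_j)-\Lambda(\hat p)=\sum_{n=-1}^1s^nB_n(p,\vartheta)+O(s^{-2}).\tag{7.2}$$

We claim that every $B_n$ vanishes. Otherwise let $n$ be the largest index with $B_n\not\equiv0$, and choose $(p_1,\vartheta_1)$ with $B_n(p_1,\vartheta_1)\ne0$. For large $s$, choose $\hat p=sp_1+O(1)$ with $\hat u\equiv\vartheta_1\pmod\pi$.

Apply (7.2) at the points $\hat p+m\pi\mathbf e_j$ for $0\le m\le cs$, where $c>0$ is small. All these points have the same $\vartheta$. So the increments have one sign, and each has modulus at least $c's^n\ge c'/s$. Their sum stays bounded away from zero. But the sum telescopes, and it tends to zero by Proposition 7. This contradiction proves the claim, and hence

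$$\Lambda(\hat p+\pi\mathbf e_j)-\Lambda(\hat p)=O(s^{-2}).\tag{7.3}$$

Finally, start from $\hat p_0=sp$. Let $\hat p_m$ have $h$-coordinates $(s+m)h_j$ and $u$-coordinates $su_j+\pi\lfloor mu_j/\pi\rfloor$. These points stay within a bounded distance of the ray through $p$. One passes from $\hat p_m$ to $\hat p_{m+1}$ by a bounded change of the $h$-coordinates and a bounded number of shifts $\pm\pi\mathbf e_j$. By (7.1), (7.3) and Proposition 7,

$$|\Lambda(\hat p_0)|\le\sum_{m\ge0}\frac C{(s+m)^2}=O(1/s).$$

The configuration $rJ$ has coordinates $sp$ with $p=p_*+O(1/s)$, so this estimate applies to it. Theorem 1 is proved. ∎
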